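\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\ch}{ch}

\begin{document}
\title{Factoring the colorings of an arrangement:\\ converses to Terao's Factorization Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The characteristic polynomial of a free hyperplane arrangement has only integer roots, but integer roots do not imply freeness. We show that freeness is equivalent to a factorization of the set which this polynomial counts. Our main theorem states that an arrangement is free if and only if its set of proper colorings, with enough colors, is a complete intersection. Here a coloring can be a coloring of a graph or signed graph, a point over a finite field, or an analogue of these which exists for every arrangement. We prove two further converses. The Solomon--Terao polynomial of a complex arrangement splits into linear factors if and only if the arrangement is free. The graded count of the proper colorings of a graph is a product of $z$-integers if and only if the graph is chordal. We also obtain restrictions on the exponents of free arrangements over finite fields and an extremal property of their complements.
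\end{abstract}

\section{Introduction}

Throughout, $K$ is a field, $V=K^\ell$ with $\ell\ge1$, and $S=K[x_1,\dots,x_\ell]$. An \emph{arrangement} is a set $\A$ of $n$ affine hyperplanes in $V$. It is \emph{central} if they all contain the origin. For $H\in\A$ we fix a defining polynomial $\alpha_H=a_Hx+c_H$, where $a_H$ is a row vector, and we put $Q=\prod_H\alpha_H$. The nonempty intersections of members of $\A$ are called \emph{flats}. Under reverse inclusion they form a poset $L$ with minimum $V$, ranked by the codimension $\rho$. The \emph{characteristic polynomial} is
$$
\chi(\A,t)=\sum_{X\in L}\mu(V,X)\,t^{\dim X}.
$$

A \emph{vector field} is a column $\theta\in S^\ell$, and its degree is the largest degree of an entry. It is \emph{logarithmic} if $\alpha_H$ divides $a_H\theta$ for all $H\in\A$. Any $\ell$ logarithmic fields are dependent along each hyperplane, so their determinant is divisible by $Q$. We call $\A$ \emph{free with exponents} $d_1,\dots,d_\ell$ if there are logarithmic fields $\theta_1,\dots,\theta_\ell$, linearly independent over $S$, such that
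$$
\deg\theta_i\le d_i\qquad\text{and}\qquad d_1+\dots+d_\ell=n.
$$
Their determinant is then $cQ$ for a nonzero constant $c$. By Saito's criterion~\cite{Sa}, \cite[Section 4.2]{OT}, this is the usual notion for central arrangements. In general it says that the cone over $\A$ is free with exponents $1,d_1,\dots,d_\ell$. Terao's Factorization Theorem~\cite{T81} asserts that in this situation
\begin{equation}\label{terao}
\chi(\A,t)=(t-d_1)\cdots(t-d_\ell).
\end{equation}
The converse fails, even for graphs. Our aim is to find forms of factorization which are equivalent to freeness.

We first review what is known. Stanley~\cite{St} obtained~\eqref{terao} for supersolvable lattices, where the roots are the block sizes of a partition of the atoms. Terao~\cite{T92} extended this to nice partitions. Hallam and Sagan~\cite{HS} extended it further by presenting the lattice as a quotient of a product, and they asked whether an approach of this kind could reach Terao's theorem and so give freeness a combinatorial meaning. Partitions of the atoms will not do this. Nice signed-graphic arrangements are free~\cite{LWZ}, but in general neither property implies the other~\cite{T92}. In fact no condition on $L$ alone can work over every field, since Tsujie~\cite{Ts} has found a free and a nonfree arrangement over $\F_{121}$ with the same lattice. Terao's conjecture that this cannot happen over $\C$ is open; see~\cite{AS} for recent progress. We do not settle it here.

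Another line of work interprets $\chi(\A,t)$ as the size of a set. This may be the set of proper colorings of a graph or signed graph~\cite{Za}, or the set of points over a finite field which avoid $\A$~\cite{CR,At}. It is these sets that we will factor. Two known algebraic criteria are close to ours in form. Freeness is equivalent to the complete intersection property for the logarithmic ideal of critical points~\cite{CDFV}, and also for the Solomon--Terao algebra~\cite{AMMN,ES}. Those objects are defined using the logarithmic vector fields, while the colorings of a graph and the points over a finite field are not. The idea of studying $\chi$ through one auxiliary vector field or form goes back to~\cite{T81,ST}, and the Frobenius vector field was used by Ziegler~\cite{Zi} and Yoshinaga~\cite{Yo}.

To see what factoring a set should mean, start with an arrangement having $d_i$ hyperplanes of the form $x_i=c$ for each $i$. Its poset of flats is a product of claws, which is the starting point of~\cite{HS}. Over $\F_q$ its complement is a Cartesian product, cut out by one equation of degree $q-d_i$ in each variable. Now take the triangle, whose lattice is the partition lattice $\Pi_3$, and use the complex $t$th roots of unity as colors, where $t\ge3$. The proper colorings do not form a Cartesian product. They are, however, the solutions of
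\begin{equation}\label{triangle}
x_1^t-1=0,\qquad h_{t-1}(x_1,x_2)=0,\qquad h_{t-2}(x_1,x_2,x_3)=0,
\end{equation}
where $h_k$ is the complete homogeneous symmetric polynomial. Similar systems exist for all chordal graphs~\cite{DL}. In both examples the number of solutions is the product of the degrees.

\begin{defi}
For nonzero $f\in S$, let $\bar f$ be its \emph{leading form}, that is, its homogeneous component of highest degree. Polynomials $f_1,\dots,f_\ell$ of positive degrees form a \emph{regular system} if the origin is the only common zero of $\bar f_1,\dots,\bar f_\ell$ over the algebraic closure of $K$. A finite set $M\subseteq V$ \emph{factors with degrees} $e_1,\dots,e_\ell$ if its vanishing ideal $I(M)$ is generated by a regular system having these degrees.
\end{defi}

Geometrically, $M$ factors when it is a complete intersection in projective space. There is also an enumerative trace of this property. Let $F_k$ be the space of functions on $M$ given by polynomials of degree at most $k$, and define the \emph{graded count}
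$$
\Hilb(M,z)=\sum_{k\ge0}\dim(F_k/F_{k-1})\,z^k.
$$
This is a polynomial whose value at $z=1$ is $|M|$. The \emph{$z$-integers} are the polynomials $[e]_z=1+z+\dots+z^{e-1}$. The commutative algebra we need is collected in one standard lemma. In it, $f$ denotes a column of polynomials and $(f)$ the ideal which they generate.

\begin{lem}\label{std}
Let $f$ be a regular system with degrees $e_1,\dots,e_\ell$.
\begin{enumerate}
\item[(a)] Every nonzero $g\in(f)$ can be written as $\sum g_if_i$ with $\deg g_i\le\deg g-e_i$. In particular $\bar g\in(\bar f)$.
\item[(b)] We have $\dim S/(f)=\dim S/(\bar f)=\prod e_i$. If $(f)=I(M)$, then $\Hilb(M,z)=\prod[e_i]_z$.
\item[(c)] Suppose that $m<e_j+e_k$ for all $j\ne k$. If $\sum g_if_i=0$ and $\deg g_i\le m-e_i$ for all $i$, then every $g_i$ is zero.
\item[(d)] Let $\Theta=Tf$ be a regular system with all degrees equal to $t$, where column $i$ of the matrix $T$ has degree at most $t-e_i$. Let $\Delta$ be the component of $\det T$ of degree $\sum(t-e_i)$. Then
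$$
(\bar\Theta):(\bar f)=(\bar\Theta,\Delta)\qquad\text{and}\qquad(\bar\Theta):\Delta=(\bar f).
$$
\end{enumerate}
\end{lem}

Parts (a)--(c) hold because $\bar f$ is a regular sequence, so its syzygies are generated by the Koszul relations. Part (d) is the determinantal lemma~\cite[Corollary 2.3.10]{BH} applied to the leading forms.

In the next section we define colorings for an arbitrary arrangement. Section~\ref{free} shows that the proper colorings of a free arrangement factor, and draws some consequences. Section~\ref{conv} proves the converse and so gives our main result, Theorem~\ref{main}. In Section~\ref{st} we show that freeness is also equivalent to the splitting of the Solomon--Terao polynomial. Section~\ref{graphs} treats graphs, for which the graded count alone decides freeness. Section~\ref{nice} gives an example which separates nice partitions from freeness in every positive characteristic. We close with some open questions.

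\section{Palettes}

The classical sets of colorings are all zero sets of logarithmic vector fields. We take this as our definition.

\begin{defi}
A \emph{palette of size $t$} for $\A$ is a logarithmic vector field $\Theta$ whose entries form a regular system with all degrees equal to $t$, and whose zero set $Z\subseteq V$ has $t^\ell$ elements. The elements of $Z$ are \emph{colorings}. Those which lie on no hyperplane of $\A$ are \emph{proper}, and we denote the set of them by $M$. We call $\Theta$ a \emph{product palette} if $Z=C_1\times\dots\times C_\ell$ with $|C_i|=t$ for all $i$.
\end{defi}

By Lemma~\ref{std}(b) we have $(\Theta)=I(Z)$. Hence the Jacobian matrix $D\Theta$ is invertible at every coloring, and every ideal containing $(\Theta)$ is the vanishing ideal of a subset of $Z$. An affine change of coordinates $x\mapsto Bx+c$ takes a palette $\Theta$ to the palette $B\Theta$.

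\begin{example}\label{pal}
The following are product palettes.
\begin{enumerate}
\item[(a)] If $K=\F_q$, take $\Theta_i=x_i^q-x_i$. Then $a_H\Theta=\alpha_H^q-\alpha_H$, and $M$ is the complement of $\A$.
\item[(b)] The arrangement of a graph has a hyperplane $x_i=x_j$ for each edge $ij$. For any set $C\subseteq K$ of $t$ colors, take $\Theta_i=\prod_{c\in C}(x_i-c)$. Then $M$ is the set of proper colorings in the usual sense.
\item[(c)] For a complex arrangement of hyperplanes $x_i=\pm x_j$ and $x_i=0$, and for odd $t\ge3$, take $\Theta_i=x_i^t-x_i$. This gives Zaslavsky's signed colorings.
\end{enumerate}
\end{example}

\begin{lem}\label{count}
Let $\Theta$ be a palette of size $t$ and let $X$ be a flat. Choose coordinates so that $X$ is given by $x_{k+1}=\dots=x_\ell=0$. Then $\Theta_{k+1},\dots,\Theta_\ell$ restrict to zero on $X$, and $\Theta_1,\dots,\Theta_k$ restrict to a regular system with all degrees equal to $t$. Consequently $|Z\cap X|=t^{\dim X}$ and
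$$
|M|=\chi(\A,t).
$$
\end{lem}

\begin{proof}
For $j>k$ the coordinate $x_j$ is a linear combination of the $\alpha_H$ with $H\supseteq X$. So $\Theta_j$ is the same combination of the $a_H\Theta$, and it restricts to zero on $X$. The same is then true of $\bar\Theta_j$. It follows that $\bar\Theta_1,\dots,\bar\Theta_k$ have no common zero on $X$ other than the origin, even over the algebraic closure. By Lemma~\ref{std}(b) the ideal $(\Theta,x_{k+1},\dots,x_\ell)$ has codimension $t^k$ as a subspace of $S$. Since it contains $(\Theta)$, it equals $I(Z\cap X)$. The formula for $|M|$ now follows by M\"obius inversion over $L$.
\end{proof}

Extending the field changes neither $L$ nor freeness. So the next lemma lets us apply our results to every arrangement.

\begin{lem}\label{exist}
If $K$ is algebraically closed, then $\A$ has a palette of every size $t>n$.
\end{lem}

\begin{proof}
Let $W$ be the vector space of logarithmic fields of degree at most $t$. We show that a general element of $W$ is a palette.

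Take $p\in V$. Let $X$ be the intersection of the hyperplanes through $p$, and let $Q_p$ be the product of the $\alpha_H$ which do not vanish at $p$. Then $W$ contains $Q_pv$ for every vector $v$ parallel to $X$. So the fields vanishing at $p$ form a subspace of codimension at least $\dim X$. This subspace contains $Q_p\cdot(x-p)$, whose Jacobian at $p$ is invertible. Hence the fields which vanish at $p$ with singular Jacobian have codimension at least $\dim X+1$. The points $p$ giving the same $X$ form a variety of dimension $\dim X$. Thus a general field has only simple zeros.

Now take $p\ne0$. Let $Y$ be the intersection of the subspaces $\ker a_H$ which contain $p$, let $R$ be the product of the $\alpha_H$ with $a_Hp\ne0$, and let $\lambda$ be a linear form with $\lambda(p)\ne0$. Then $W$ contains $\lambda^{t-\deg R}Rv$ for all $v\in Y$. So the fields whose component of degree $t$ vanishes at $p$ have codimension at least $\dim Y$. The lines $Kp$ giving the same $Y$ form a variety of dimension $\dim Y-1$. Thus a general field is a regular system with all degrees equal to $t$. Its zeros are simple, so there are $t^\ell$ of them by Lemma~\ref{std}(b).
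\end{proof}

\section{Free Arrangements}\label{free}

For a free arrangement, the equations of $M$ are found by expanding the palette in a basis.

\begin{thm}\label{forward}
Let $\A$ be free with exponents $d_1\le\dots\le d_\ell$, and let $\Theta$ be a palette of size $t$.
\begin{enumerate}
\item[(a)] If $t>d_\ell$, then $M$ factors with degrees $t-d_1,\dots,t-d_\ell$. In particular
$$
\Hilb(M,z)=\prod_{i=1}^\ell[t-d_i]_z.
$$
\item[(b)] If $t\le d_\ell$, then $t$ is one of the exponents and $M$ is empty.
\end{enumerate}
\end{thm}

\begin{proof}
Let $T$ be the matrix with columns $\theta_1,\dots,\theta_\ell$, so that $\det T=cQ$, and put $f=T^{-1}\Theta$. By Cramer's rule, $cQf_i$ is the determinant of $\ell$ logarithmic fields whose degrees sum to at most $n-d_i+t$. So $f_i$ is a polynomial of degree at most $t-d_i$.

We claim that $(f)=I(M)$. Since $\Theta=Tf$, the ideal $(f)$ contains $(\Theta)$ and is the vanishing ideal of a set of colorings. If $p\in M$, then $T(p)$ is invertible and so $f(p)=0$. Conversely, if $f(p)=0$, then differentiating $\Theta=Tf$ gives
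\begin{equation}\label{jac}
D\Theta(p)=T(p)\,Df(p).
\end{equation}
The left side is invertible, so $Q(p)\ne0$ and $p\in M$. This proves the claim.

Suppose that $f_i\ne0$ for some $i$ with $d_i=t$. Then $f_i$ is a nonzero constant, $M$ is empty, and we are in case (b). Otherwise $f_i=0$ whenever $d_i\ge t$. Comparing components of degree $t$ in $\Theta=Tf$, we see that $(\bar\Theta)$ lies in the ideal generated by the components of degree $t-d_i$ of those $f_i$ with $d_i<t$. These forms of positive degree therefore have no common zero besides the origin. So there are $\ell$ of them and none is zero. This is case (a).
\end{proof}

Together with Lemmas~\ref{count} and~\ref{exist}, part (a) gives~\eqref{terao} for all integers $t>n$, and hence identically. So Terao's theorem is B\'ezout's theorem applied to the proper colorings.

\begin{example}
Consider the arrangement $D_\ell$ of all hyperplanes $x_i=\pm x_j$. For $\ell\ge4$ it has no nice partition~\cite{HR}. Put $P=x_1\cdots x_\ell$. A basis is given by the fields with $i$th entries $x_i^{2k-1}$ for $1\le k<\ell$, together with the field with $i$th entry $P/x_i$. For odd $t\ge2\ell-1$, divide $y^{(t+1)/2}-y$ by $\prod_i(y-x_i^2)$ and call the remainder $\sum_{k<\ell}r_ky^k$. Setting $y=0$ shows that $P^2$ divides $r_0$. Setting $y=x_i^2$ gives
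$$
x_i^t-x_i=\frac{r_0}{P}\cdot\frac{P}{x_i}+\sum_{k=1}^{\ell-1}r_kx_i^{2k-1}.
$$
So the proper signed colorings are cut out by $r_0/P,r_1,\dots,r_{\ell-1}$, which have degrees $t-\ell+1$ and $t-1,t-3,\dots,t-2\ell+3$.
\end{example}

Part (b) restricts the exponents in a way that~\eqref{terao} does not. For results of this kind in rank three see~\cite{Zi,Yo}.

\begin{cor}
Let $\A$ be free with largest exponent $d$.
\begin{enumerate}
\item[(a)] If $\A$ is defined over $\F_q$, then every power $q^k$ with $q\le q^k\le d$ is an exponent.
\item[(b)] If $\A$ consists of complex hyperplanes of the forms $x_i=0$ and $x_i=\zeta x_j$ with $\zeta^r=1$, then every $t\equiv1\pmod r$ with $2\le t\le d$ is an exponent.
\end{enumerate}
\end{cor}

\begin{proof}
Use the palette $\Theta_i=x_i^t-x_i$. In (a) we take $t=q^k$ and work over $\F_t$.
\end{proof}

Factorization also forces the set of proper colorings to be as small as possible.

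\begin{cor}
Let $\A$ be free and let $\Theta$ be a palette of size $t$. Every polynomial $F$ with $\bar F=\bar Q$ is nonzero on at least $\chi(\A,t)$ colorings. In particular, if the hyperplanes of a free arrangement over $\F_q$ are translated independently, then the number of points which they cover does not increase.
\end{cor}

\begin{proof}
We may assume that we are in case (a) of Theorem~\ref{forward}, and we keep the notation of its proof. Let $N$ be the set of colorings at which $F$ is nonzero. If $g\in I(N)$ is nonzero, then $gF\in I(Z)$, so $\bar g\bar Q\in(\bar\Theta)$ by Lemma~\ref{std}(a). Part (d) of that lemma, with $\Delta=c\bar Q$, gives $\bar g\in(\bar f)$. An ideal has the same codimension in $S$ as its ideal of leading forms. Theref $|N|\ge\dim S/(\bar f)=\chi(\A,t)$.
\end{proof}

\section{Recovering Freeness from the Colorings}\label{conv}

We now read the equation $\Theta=Tf$ in the other direction. If $M$ factors, then such a matrix $T$ exists, and we must show that its columns are logarithmic and have the right degrees. The first lemma bounds the degrees.

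\begin{lem}\label{degrees}
Let $\Theta$ be a palette of size $t$, and suppose that $I(M)$ is generated by a regular system $f$ with degrees $e_1,\dots,e_\ell$. Then $\Theta=Tf$ for a polynomial matrix $T$ with $\det T\ne0$ whose $i$th column has degree at most $t-e_i$. Moreover $e_i\le t$ for all $i$, and
$$
\sum_{i=1}^\ell(t-e_i)\le n.
$$
\end{lem}

\begin{proof}
The entries of $\Theta$ vanish on $M$, so Lemma~\ref{std}(a) provides $T$ with the stated degrees. The set $M$ has $\prod e_i\ge1$ elements, and equation~\eqref{jac} at any of them shows that $\det T\ne0$. No column of $T$ is zero, so $e_i\le t$.

Since $M$ is nonempty, $Q\notin I(Z)$. Choose a polynomial $F$ of least degree which agrees with $Q$ on $Z$. Then $\bar F\notin(\bar\Theta)$, as otherwise we could lower the degree by subtracting an element of $(\Theta)$. Each $Ff_i$ vanishes on $Z$, so by parts (a) and (d) of Lemma~\ref{std},
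$$
\bar F\in(\bar\Theta):(\bar f)=(\bar\Theta,\Delta).
$$
This ideal agrees with $(\bar\Theta)$ in degrees below $\sum(t-e_i)$. Hence $n\ge\deg F\ge\sum(t-e_i)$.
\end{proof}

The second lemma is the key step.

\begin{lem}\label{key}
In the situation of Lemma~\ref{degrees}, suppose also that $e_j+e_k>t$ whenever $j\ne k$. Then $\A$ is free with exponents $t-e_1,\dots,t-e_\ell$.
\end{lem}

\begin{proof}
Fix $H\in\A$. The quotient $a_H\Theta/\alpha_H$ is a polynomial of degree at most $t-1$. It vanishes on $M$, because $\Theta$ vanishes there and $\alpha_H$ does not. By Lemma~\ref{std}(a) it equals $bf$ for a row $b$ with $\deg b_i\le t-1-e_i$. Thus
$$
(a_HT-\alpha_Hb)f=0.
$$
Entry $i$ of the row in parentheses has degree at most $t-e_i$. Lemma~\ref{std}(c) with $m=t$ now gives $a_HT=\alpha_Hb$.

This holds for every $H$, so the columns of $T$ are logarithmic. They are independent, so $\det T$ is a nonzero multiple of $Q$ and $\sum(t-e_i)\ge n$. By Lemma~\ref{degrees} equality holds, and $\A$ is free.
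\end{proof}

It remains to see that the extra hypothesis holds once there are enough colors. Let $A_i$ be the set of $H\in\A$ for which the last nonzero entry of $a_H$ is in position $i$. We call $(A_1,\dots,A_\ell)$ the partition \emph{induced by the coordinates}. When $\A$ is central, it is induced by a multichain in the sense of~\cite{HS}. We make no assumption that it is nice.

\begin{lem}\label{greedy}
For a product palette of size $t$, no nonzero polynomial of degree less than $t-\max_i|A_i|$ vanishes on $M$.
\end{lem}

\begin{proof}
We induct on $\ell$, using only that $Z$ is a product of sets of size $t$. The case of no variables is trivial. Let $g$ be a nonzero polynomial of degree less than $t-\max_i|A_i|$, and let $g'$ be its leading coefficient as a polynomial in $x_\ell$. By induction there is a point of $C_1\times\dots\times C_{\ell-1}$ which avoids $A_1,\dots,A_{\ell-1}$ and at which $g'\ne0$. It extends to a proper coloring in at least $t-|A_\ell|>\deg g$ ways, and $g$ cannot vanish at all of these.
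\end{proof}

We can now prove our main result.

\begin{thm}\label{main}
Let $\A$ be an arrangement of $n$ hyperplanes over any field, and let $\Theta$ be a palette of size $t$. Suppose that one of the following holds.
\begin{enumerate}
\item[(i)] We have $t>n$.
\item[(ii)] The palette is a product and $t>2\max_i|A_i|$.
\end{enumerate}
Then, for integers $d_1,\dots,d_\ell$, the following are equivalent.
\begin{enumerate}
\item[(1)] The arrangement $\A$ is free with exponents $d_1,\dots,d_\ell$.
\item[(2)] The set of proper colorings factors with degrees $t-d_1,\dots,t-d_\ell$.
\item[(3)] The proper colorings satisfy a regular system with degrees $t-d_1,\dots,t-d_\ell$, and $\chi(\A,t)\ge\prod(t-d_i)$ for this one value of $t$.
\end{enumerate}
\end{thm}

\begin{proof}
First note that $M$ is nonempty. Under (i) this holds because $I(Z)$ contains no nonzero polynomial of degree less than $t$, so $Q\notin I(Z)$. Under (ii) it follows from Lemma~\ref{greedy} applied to the constant $1$.

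$(1)\Rightarrow(2)$ Since $M$ is nonempty, we are in case (a) of Theorem~\ref{forward}.

$(2)\Leftrightarrow(3)$ If $f$ is a regular system of these degrees vanishing on $M$, then $S/(f)$ maps onto $S/I(M)$. The two spaces have dimensions $\prod(t-d_i)$ and $\chi(\A,t)$. So $(f)=I(M)$ exactly when the inequality in (3) holds.

$(2)\Rightarrow(1)$ Put $e_i=t-d_i$. Under (i), Lemma~\ref{degrees} shows that the $d_i$ are nonnegative with sum at most $n$. So $e_j+e_k\ge2t-n>t$ for $j\ne k$. Under (ii), Lemma~\ref{greedy} gives $e_i>t/2$ for all $i$. In both cases Lemma~\ref{key} applies.
\end{proof}

In particular, an arrangement of fewer than $q$ hyperplanes in $\F_q^\ell$ is free if and only if its complement factors. Hypothesis (ii) allows $t$ to stay fixed while $n$ and $\ell$ grow. Some lower bound on $t$ is needed. The $4$-cycle is not free, yet its two proper colorings with two colors form a set which factors with degrees $1,1,1,2$.

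\section{The Solomon--Terao Polynomial}\label{st}

Theorem~\ref{main} replaces $\chi$ by a set. One can instead replace it by a polynomial with an extra variable. In this section $\A$ is a central arrangement in $\C^\ell$.

Let $D^p$ be the module of all $\eta\in\bigwedge^pS^\ell$ whose contraction with $a_H$ is divisible by $\alpha_H$ for each $H$, graded by the degree of the coefficients. These modules are reflexive. We have $D^0=S$ and $D^\ell\cong QS$, while $D^1$ is the module of logarithmic fields. Writing $\Hilb$ also for the Hilbert series of a graded module, define
$$
\Psi(\A;z,t)=\sum_{p=0}^\ell\Hilb(D^p,z)\,\bigl(t(z-1)-1\bigr)^p.
$$
Solomon and Terao~\cite{ST} proved that $\Psi$ is a polynomial and that $\Psi(\A;1,t)=(-1)^\ell\chi(\A,t)$. If $\A$ is free, then $D^p=\bigwedge^pD^1$, and so
\begin{equation}\label{psi}
\Psi(\A;z,t)=\prod_{i=1}^\ell\bigl([d_i]_z-tz^{d_i}\bigr),
\end{equation}
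where $[0]_z=0$. We will prove that this form of the Factorization Theorem has a converse, with no tameness or other hypothesis on $\A$.

We use three standard facts about torsion-free sheaves on complex projective space of dimension at least two. Chern characters are identified with their degrees, and semistability refers to the slope $c_1/\mathrm{rank}$.
\begin{enumerate}
\item[(F1)] Every such sheaf has a filtration whose quotients are torsion-free and semistable, with strictly decreasing slopes~\cite[Section 1.6]{HL}.
\item[(F2)] A semistable sheaf of rank $r$ and slope $m$ satisfies Bogomolov's inequality $2\ch_2\le rm^2$~\cite[Theorem 7.3.1]{HL}.
\item[(F3)] A semistable reflexive sheaf with $c_1=\ch_2=0$ is trivial. Indeed, by~\cite[Theorems 1 and 2]{Si} it is an iterated extension of unitary flat bundles, and projective space is simply connected with $H^1(\cO)=0$.
\end{enumerate}

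\begin{thm}\label{psithm}
A central complex arrangement $\A$ is free if and only if $\Psi(\A;z,t)$, as a polynomial in $t$, splits into linear factors over $\C(z)$.
\end{thm}

\begin{proof}
One direction is~\eqref{psi}. For the other we may assume $\ell\ge3$, since central arrangements in smaller dimensions are free.

First we identify the factors. The polynomial
$$
F(z,y)=(1-z)^\ell\sum_p\Hilb(D^p,z)\,y^{\ell-p}\in\mathbb Z[z,y]
$$
is monic in $y$ and has constant term $z^n$. If $\Psi$ splits, then $F=\prod(y+u_i)$ with $u_i\in\C(z)$. The $u_i$ are integral over $\C[z]$, so they are polynomials. Their product is $z^n$, so they are monomials. Since $D^p$ has rank $\binom{\ell}{p}$, we have $F(1,y)=(y+1)^\ell$. Therefore $u_i=z^{d_i}$ for integers $d_1\le\dots\le d_\ell$ with sum $n$. It follows that
\begin{equation}\label{low}
D^p\text{ has no nonzero element of degree less than }d_1+\dots+d_p.
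\end{equation}
It also follows that the sheaf $E$ on $\mathbb P^{\ell-1}$ associated with $D^1$ has the Hilbert polynomial of $\bigoplus\cO(-d_i)$. Hence
$$
c_1(E)=-n\qquad\text{and}\qquad 2\ch_2(E)=\sum d_i^2.
$$

Next, let $0=E_0\subset\dots\subset E_k=E$ be the filtration in (F1). Let $G_j=E_j/E_{j-1}$ have rank $r_j$ and slope $-m_j$. List each $m_j$ exactly $r_j$ times to obtain numbers $\lambda_1\le\dots\le\lambda_\ell$ with sum $n$, and put
$$
s_p=\sum_{i\le p}(\lambda_i-d_i).
$$
If $\lambda_p<\lambda_{p+1}$, then $p$ is the rank of some $E_j$. The exterior product gives a nonzero map from $\bigwedge^pE_j$ to the sheaf of $D^p$. Since the target is reflexive, this map extends to the double dual, which is $\cO(-\lambda_1-\dots-\lambda_p)$. We obtain a nonzero element of $D^p$ of degree $\lambda_1+\dots+\lambda_p$, so $s_p\ge0$ by~\eqref{low}. Summation by parts, using $s_\ell=0$, gives
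$$
\sum_i d_i^2-\sum_i\lambda_i^2=\sum_i(d_i-\lambda_i)^2+2\sum_{p<\ell}(\lambda_{p+1}-\lambda_p)s_p,
$$
and every term on the right is nonnegative. On the other hand, (F2) gives
$$
\sum_i d_i^2=\sum_j2\ch_2(G_j)\le\sum_jr_jm_j^2=\sum_i\lambda_i^2.
$$
We conclude that $\lambda_i=d_i$ for all $i$ and that every $G_j$ attains equality in (F2). In particular $m_j$ is an integer, and $G_j(m_j)$ has $c_1=\ch_2=0$.

The double dual of $G_j(m_j)$ is semistable of slope zero. Its $\ch_2$ is the degree of the codimension two cycle of $G_j^{**}/G_j$, and by (F2) this nonnegative number is zero. So $G_j$ agrees with $G_j^{**}$ outside a closed set of codimension at least three. By (F3) we also have $G_j^{**}\cong\cO(-m_j)^{r_j}$.

Thus $E$ is an iterated extension of line bundles $\cO(m)$ on an open set $U$ whose complement has codimension at least three. For such $U$ we have $H^1(U,\cO(m))=H^1(\mathbb P^{\ell-1},\cO(m))=0$ for all $m$, so the extensions split. A reflexive sheaf is determined by its restriction to $U$, and therefore $E\cong\bigoplus\cO(-d_i)$. Finally $D^1=\bigoplus_mH^0(E(m))$ is a free module.
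\end{proof}

\section{An Application in Graph Theory}\label{graphs}

Let $G$ be a simple graph with vertices $1,\dots,\ell$ and $n$ edges. We work over $\C$ with the palette of Example~\ref{pal}(b), so that $|M|$ is the chromatic polynomial $P(G,t)$. The arrangement of $G$ is free if and only if $G$ is chordal~\cite{St}, \cite[Theorem 3.3]{ER}. The block $A_i$ consists of the edges from $i$ to smaller vertices. So Theorem~\ref{main} has the following consequence.

\begin{cor}
Suppose that the vertices of $G$ can be ordered so that each has at most $k$ earlier neighbors, and let $t>2k$. Then the proper $t$-colorings of $G$ factor if and only if $G$ is chordal.
\end{cor}

For planar graphs, for instance, any $t\ge11$ will do. The number of colorings cannot detect chordality. Read observed that $K_6$ with one edge subdivided is not chordal and has chromatic polynomial $t(t-1)(t-2)(t-3)^3(t-4)$; see~\cite{CM}. We will show that the graded count admits no such examples.

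Let $\Omega$ be the module of logarithmic $1$-forms of a central arrangement. Its elements are the quotients $g/Q$, where $g$ is a row of polynomials whose restriction to each $H$ is a polynomial multiple of $a_H$. We give $g/Q$ degree $\deg g-n$. This graded module is dual to $D^1$~\cite[Section 4.4]{OT}. Put
$$
h(z)=(1-z)^\ell\Hilb(\Omega,z).
$$
This is a Laurent polynomial with $h(1)=\ell$ and with no exponent below $-n$. It can be read off from the colorings.

\begin{lem}\label{forms}
For a central arrangement and a palette of size $t>n$,
$$
(1-z)^\ell\Hilb(M,z)\equiv1-z^th(z)\pmod{z^{2t-n}}.
$$
\end{lem}

\begin{proof}
It suffices to show, for $m<2t-n$, that $g/Q\mapsto g\Theta/Q$ is a bijection from the elements of $\Omega$ of degree at most $m-t$ to the elements of $I(M)$ of degree at most $m$.

Since $\Theta$ is logarithmic, $g\Theta$ is divisible by every $\alpha_H$. So $g\Theta/Q$ is a polynomial of degree at most $m$, and it vanishes on $M$. We have $\deg g\le m+n-t<t$, so the map is injective by Lemma~\ref{std}(c).

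Now let $f\in I(M)$ have degree at most $m$. Then $Qf\in I(Z)$, so $Qf=g\Theta$ for a row $g$ with $\deg g\le m+n-t<t$. Fix $H$ and choose coordinates with $\alpha_H=x_\ell$. By Lemma~\ref{count}, restriction to $H$ gives the relation $\sum_{j<\ell}g_j\Theta_j=0$ for a regular system on $H$. By Lemma~\ref{std}(c), the entries $g_1,\dots,g_{\ell-1}$ restrict to zero. Hence $g/Q\in\Omega$.
\end{proof}

The next lemma compares $h$ with the chromatic roots. A \emph{hole} is an induced cycle of length at least four.

\begin{lem}\label{holes}
Let $d_1,\dots,d_\ell$ be the complex roots of $P(G,t)$. Suppose that the shortest holes of $G$ have length $k+1$ and that there are $N$ of them. Then, as power series in $s$,
$$
h(e^{-s})-\sum_{i=1}^\ell e^{d_is}=-N\,\frac{(-s)^k}{(k-1)!}+O(s^{k+1}).
$$
\end{lem}

\begin{proof}
For a flat $Y$, let $\A_Y$ be the arrangement in $V$ of the hyperplanes containing $Y$. It is the arrangement of a spanning subgraph of $G$ whose components are induced. Let $h_Y$ be its Laurent polynomial, let $\delta(Y)$ be the left side of the displayed equation computed for $\A_Y$, and put
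$$
\hat\delta(X)=\sum_{Y\le X}\mu(Y,X)\,\delta(Y).
$$
By M\"obius inversion, the series we want is $\sum_{X\in L}\hat\delta(X)$.

We claim that $\hat\delta(X)=O(s^{\rho(X)})$. The locality theorem of Solomon and Terao~\cite{ST}, \cite[Section 4.6]{OT}, applied to logarithmic $1$-forms, states that $\sum_{Y\le X}\mu(Y,X)h_Y(z)$ is divisible by $(1-z)^{\rho(X)}$. This handles the first part of $\delta$.

For the second part, let $p_j(Y)$ be the $j$th power sum of the roots of $\chi(\A_Y,t)$. The coefficient of $t^{\ell-i}$ in that polynomial is the sum of $\mu(V,W)$ over the flats $W\le Y$ of rank $i$. By Newton's identities and the subadditivity of rank under joins, $p_j$ is a linear combination of the indicator functions of the conditions $W\le Y$ with $\rho(W)\le j$. The M\"obius transform of such an indicator is supported at $W$. So $\sum_{Y\le X}\mu(Y,X)p_j(Y)=0$ for $j<\rho(X)$, which proves the claim.

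If the graph of $Y$ is chordal, then $\A_Y$ is free, and $\delta(Y)=0$ by duality and~\eqref{terao}. The only flats of rank at most $k$ whose graphs are not chordal are the $N$ flats $X$ given by a shortest hole together with isolated vertices. For these, $\hat\delta(X)=\delta(X)$. It remains to compute this series.

Choose the linear forms of the hole so that $\alpha_0+\dots+\alpha_k=0$. The forms $d\alpha_i/\alpha_i$, together with $\ell-k$ constant forms complementary to the span of the $d\alpha_i$, define a map
$$
\bigl(S^{k+1}/S(\alpha_0,\dots,\alpha_k)\bigr)\oplus S^{\ell-k}\longrightarrow\Omega(\A_X).
$$
Away from $X$ the hyperplanes cross normally, so there both sides are locally free and the map is an isomorphism. The source has projective dimension one and $X$ has codimension $k\ge3$, so the source is reflexive. The map is therefore an isomorphism everywhere, and
$$
h_X(z)=(k+1)z^{-1}+\ell-k-1.
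$$
The chromatic polynomial of the cycle is $(t-1)^{k+1}+(-1)^{k+1}(t-1)$. So the roots of $\chi(\A_X,t)$ are $1$, the $k$ numbers $1-\zeta$ with $\zeta^k=1$, and $\ell-k-1$ further zeros. Hence
$$
\delta(X)=e^s\Bigl(k-\sum_{\zeta^k=1}e^{-\zeta s}\Bigr)=-\frac{(-s)^k}{(k-1)!}+O(s^{k+1}),
$$
which completes the proof.
\end{proof}

\begin{thm}\label{graphthm}
For every graph $G$ there is a $t_0$ such that, for every set of $t\ge t_0$ complex colors, the following are equivalent.
\begin{enumerate}
\item[(1)] The graph $G$ is chordal.
\item[(2)] The set $M$ of proper colorings factors.
\item[(3)] The polynomial $\Hilb(M,z)$ is a product of $z$-integers.
\end{enumerate}
\end{thm}

\begin{proof}
The implications $(1)\Rightarrow(2)\Rightarrow(3)$ follow from Theorem~\ref{main} and Lemma~\ref{std}(b).

For $(3)\Rightarrow(1)$, take $t\ge n+2$ so large that every exponent in $z^th(z)$ is less than $2t-2n$. Write $\Hilb(M,z)=\prod[e_i]_z$ with all $e_i\ge2$. By Lemma~\ref{forms} the coefficient of $z$ is $\ell$, so there are $\ell$ factors and
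$$
\prod_{i=1}^\ell(1-z^{e_i})\equiv1-z^th(z)\pmod{z^{2t-n}}.
$$
Comparing the lowest nonconstant terms gives $e_i\ge t-n$ for all $i$. Hence $\sum z^{e_i}\equiv z^th(z)$ modulo $z^{2t-2n}$. Since $h(1)=\ell$, none of the $\ell$ terms on the left is lost in this congruence. So
$$
h(z)=\sum_{i=1}^\ell z^{-d_i},\qquad\text{where }d_i=t-e_i.
$$
In particular the multiset of the $d_i$ depends only on $G$.

Setting $z=1$ in the graded count shows that the polynomials $P(G,u)$ and $\prod(u-d_i)$ agree at $u=t$. Both depend only on $G$, so after increasing $t_0$ we may conclude that they are equal. The left side of the equation in Lemma~\ref{holes} is then zero. Thus $G$ has no hole.
\end{proof}

\section{Comparison with Nice Partitions}\label{nice}

A partition of a central arrangement is \emph{nice} if every choice of one hyperplane from each block is independent and, for each flat other than $V$, some block has exactly one hyperplane containing it. The block sizes are then the nonzero roots of $\chi$~\cite{T92,HS}. We saw with $D_\ell$ that the colorings can factor when no nice partition exists. We now show how far a nice arrangement can be from free. An arrangement is \emph{formal} if the linear relations among the $\alpha_H$ are spanned by those with three terms.

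\begin{prop}
For every prime power $q$ there is a central arrangement of rank three over $\F_{q^6}$ which has a nice partition but is neither free nor formal.
\end{prop}

\begin{proof}
We describe the hyperplanes by the corresponding points of the dual plane. The projective plane over $\F_{q^2}$ can be partitioned into $q^2-q+1$ Baer subplanes, and a line meets each of them in $1$ or $q+1$ points~\cite[Chapter 4]{Hi}. A line has $q^2+1$ points, so it meets exactly one of them in $q+1$ points. Let $R$ and $B$ be two of these subplanes. Let $o=(1:w:w^2)$, where $w$ generates $\F_{q^6}$ over $\F_{q^2}$. Then $o$ lies on no line defined over $\F_{q^2}$.

Consider the partition $(\{o\},R,B)$. Every transversal is independent by the choice of $o$. A line spanned by two points of $R\cup B$ meets at least one of $R$ and $B$ in a single point. The other spanned lines, and the whole plane, contain $o$. So the partition is nice, and the roots of $\chi$ are $1,m,m$ with $m=q^2+q+1$.

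The point $o$ is in the span of the others but in no dependent triple, so the arrangement is not formal. If it were free, every logarithmic field of degree less than $m$ would be a multiple of $(x_1,x_2,x_3)$. But $\alpha_o\cdot(x_1^{q^2},x_2^{q^2},x_3^{q^2})$ is logarithmic of degree $q^2+1$ and is not such a multiple.
\end{proof}

It follows that the implication from niceness to formality in~\cite[Theorem 1.1]{MMR} does not hold for arrangements in positive characteristic.

\section{Open Questions and Future Work}

We have proved that the graded count detects freeness only for graphs. Is every arrangement free if $\Hilb(M,z)$ is a product of $z$-integers for a large palette? Our proof uses the fact that all nonfree flats of least rank contribute the same nonzero leading term in Lemma~\ref{holes}. For other arrangements these terms might vanish or cancel.

It would be good to know the best constant in hypothesis (ii) of Theorem~\ref{main}. The factor $2$ is used only to exclude Koszul relations in Lemma~\ref{key}. Even for graphs we do not know whether it can be lowered.

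The example of the previous section depends on Baer subplanes. We do not know whether a nice arrangement in characteristic zero must be free. By Theorem~\ref{main}, a proof would amount to constructing, for each block of size $d$, an equation of degree $t-d$ for the proper colorings in such a way that these equations form a regular system. The equations~\eqref{triangle} do this for $\Pi_3$.

Finally, Theorem~\ref{main} turns Terao's conjecture over $\C$ into a question about finite sets. Two arrangements with the same lattice have equally many proper colorings. The conjecture says that, for large palettes, if one of these two sets is a complete intersection then so is the other.

\begin{thebibliography}{99}
\small

\bibitem{AMMN} T. Abe, T. Maeno, S. Murai, and Y. Numata, Solomon--Terao algebra of hyperplane arrangements, \emph{J. Math. Soc. Japan} 71 (2019), 1027--1047.

\bibitem{AS} C. Anghel and R. Stan, Generic splitting types and Terao's conjecture for seventeen and eighteen lines, arXiv:2611.21506.

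\bibitem{At} C. A. Athanasiadis, Characteristic polynomials of subspace arrangements and finite fields, \emph{Adv. Math.} 122 (1996), 193--233.

\bibitem{BH} W. Bruns and J. Herzog, \emph{Cohen--Macaulay Rings}, revised edition, Cambridge University Press, 1998.

\bibitem{CM} P. J. Cameron and K. Morgan, Algebraic properties of chromatic roots, \emph{Electron. J. Combin.} 24 (2017), Paper 1.21.

\bibitem{CDFV} D. Cohen, G. Denham, M. Falk, and A. Varchenko, Critical points and resonance of hyperplane arrangements, \emph{Canad. J. Math.} 63 (2011), 1038--1057.

\bibitem{CR} H. Crapo and G.-C. Rota, \emph{On the Foundations of Combinatorial Theory: Combinatorial Geometries}, MIT Press, 1970.

\bibitem{DL} J. A. De Loera, S. Margulies, M. Pernpeintner, E. Riedl, D. Rolnick, G. Spencer, D. Stasi, and J. Swenson, Graph-coloring ideals: Nullstellensatz certificates, Gr\"obner bases for chordal graphs, and hardness of Gr\"obner bases, in \emph{Proc. ISSAC 2015}, 133--140.

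\bibitem{ER} P. H. Edelman and V. Reiner, Free hyperplane arrangements between $A_{n-1}$ and $B_n$, \emph{Math. Z.} 215 (1994), 347--365.

\bibitem{ES} R. Epure and M. Schulze, A Saito criterion for holonomic divisors, \emph{Manuscripta Math.} 160 (2019), 1--8.

\bibitem{HS} J. Hallam and B. E. Sagan, Factoring the characteristic polynomial of a lattice, \emph{J. Combin. Theory Ser. A} 136 (2015), 39--63.

\bibitem{Hi} J. W. P. Hirschfeld, \emph{Projective Geometries over Finite Fields}, second edition, Oxford University Press, 1998.

\bibitem{HR} T. Hoge and G. R\"ohrle, Nice reflection arrangements, \emph{Electron. J. Combin.} 23 (2016), Paper 2.9.

\bibitem{HL} D. Huybrechts and M. Lehn, \emph{The Geometry of Moduli Spaces of Sheaves}, second edition, Cambridge University Press, 2010.

\bibitem{LWZ} W. Liang, S. Wang, and Y. Zhou, Nice partitions of signed-graphic arrangements are inductive factorizations, arXiv:2610.38412.

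\bibitem{MMR} T. M\"oller, P. M\"ucksch, and G. R\"ohrle, On formality and combinatorial formality for hyperplane arrangements, \emph{Discrete Comput. Geom.} (2024); arXiv:2202.09104.

\bibitem{OT} P. Orlik and H. Terao, \emph{Arrangements of Hyperplanes}, Springer, 1992.

\bibitem{Sa} K. Saito, Theory of logarithmic differential forms and logarithmic vector fields, \emph{J. Fac. Sci. Univ. Tokyo Sect. IA Math.} 27 (1980), 265--291.

\bibitem{Si} C. T. Simpson, Higgs bundles and local systems, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 75 (1992), 5--95.

\bibitem{ST} L. Solomon and H. Terao, A formula for the characteristic polynomial of an arrangement, \emph{Adv. Math.} 64 (1987), 305--325.

\bibitem{St} R. P. Stanley, Supersolvable lattices, \emph{Algebra Universalis} 2 (1972), 197--217.

\bibitem{T81} H. Terao, Generalized exponents of a free arrangement of hyperplanes and Shephard--Todd--Brieskorn formula, \emph{Invent. Math.} 63 (1981), 159--179.

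\bibitem{T92} H. Terao, Factorizations of the Orlik--Solomon algebras, \emph{Adv. Math.} 91 (1992), 45--53.

\bibitem{Ts} S. Tsujie, A counterexample to Terao's conjecture for free hyperplane arrangements over $\F_{121}$, arXiv:2611.35004.

\bibitem{Yo} M. Yoshinaga, Free arrangements over finite field, \emph{Proc. Japan Acad. Ser. A Math. Sci.} 82 (2006), 179--182.

\bibitem{Za} T. Zaslavsky, Signed graph coloring, \emph{Discrete Math.} 39 (1982), 215--228.

\bibitem{Zi} G. M. Ziegler, Matroid representations and free arrangements, \emph{Trans. Amer. Math. Soc.} 320 (1990), 525--541.

\end{thebibliography}
\end{document}
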